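\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bC}{\mathbb C}
\newcommand{\Vc}{\mathbf{Vec}}
\newcommand{\sVec}{\mathbf{sVec}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\fl}{\mathrm{fl}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Map}{Map}
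\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\FP}{FPdim}

\title{Fibre 2-functors and locality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a symmetric tensor $2$-category in characteristic zero admits a fibre $2$-functor to super $2$-vector spaces if and only if its category of scalars has moderate growth. Neither finiteness nor semisimplicity is assumed, and the $2$-functor is determined by its restriction to the scalars.

The same argument shows that unitarity forces locality in codimension two. In every dimension, and for every tangential structure with a reflection, a unitary topological field theory in Atiyah's sense is the restriction of a unique once-extended theory. The only obstruction to dropping the word ``super'' is the Klein invariant of Johnson-Freyd and Reutter, and it vanishes for bosonic unitary oriented theories.

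We also answer a question left open by those authors: every super-modular category, pseudo-unitary or not, admits a minimal modular extension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and statement of the main result}

This paper extends Deligne's theorem on fibre functors from categories to $2$-categories, and uses the extension to derive locality of topological field theories from unitarity. The ground field $k$ is algebraically closed of characteristic zero. It is $\bC$ whenever unitarity is discussed.

A \emph{symmetric tensor category} is a rigid symmetric monoidal $k$-linear abelian category $\cE$ with $\End(I)=k$ which is \emph{locally finite}: its objects have finite length and its hom-spaces are finite-dimensional. It has \emph{moderate growth} if, for each object $v$, the length of $v^{\otimes m}$ grows at most exponentially in $m$. A \emph{fibre functor} is an exact faithful linear symmetric monoidal functor $\cE\to\sVec$ to finite-dimensional super vector spaces. Deligne proved that a fibre functor exists if and only if $\cE$ has moderate growth \cite{Del}. In physical terms, particles in high dimensions are bosons or fermions charged under a group.

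Extended operators form higher categories, and one would like the same control over them. The natural target one level up is the $2$-category $2\sVec$ of separable superalgebras and their bimodules. The need for it is visible in the work of Johnson-Freyd and Reutter on minimal nondegenerate extensions \cite[\S3]{JFR}. Their proof turns on a symmetric fusion $2$-category $2\Vc^\tau[\bZ_2]$ which maps to $2\sVec$, but which a Klein bottle invariant prevents from mapping to $2\Vc$. D\'ecoppet and Yu constructed fibre $2$-functors on all symmetric fusion $2$-categories \cite{DY}, using the fact that fusion $2$-categories without line operators are grouplike \cite{JFY}. Johnson-Freyd and Reutter have also described in lectures a Galois theory for semisimple higher categories. The hypotheses of Deligne's theorem are much weaker than these, and we adopt their direct analogue.

\begin{definition}
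A symmetric monoidal $2$-category $\cC$ is \emph{rigid} if its objects have duals and its $1$-morphisms have both adjoints. Its category of \emph{scalars} is $\Omega\cC:=\End(I)$. A \emph{symmetric tensor $2$-category} is a rigid $k$-linear symmetric monoidal $2$-category whose hom-categories are locally finite abelian, with $\End(\id_I)=k$. A \emph{fibre $2$-functor} is a linear symmetric monoidal $2$-functor $\cC\to2\sVec$ which is exact and faithful on hom-categories.
\end{definition}

The scalars of a symmetric tensor $2$-category form a symmetric tensor category. It may be the representation category of any affine supergroup, reductive or not, and $\cC$ may have infinitely many components.

\begin{mainthm}
Let $\cC$ be a symmetric tensor $2$-category. Every fibre functor on $\Omega\cC$ extends to a fibre $2$-functor on $\cC$, uniquely up to equivalence. In particular, $\cC$ admits a fibre $2$-functor if and only if $\Omega\cC$ has moderate growth.
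\end{mainthm}

No growth condition is placed on the objects of $\cC$, and no new obstruction appears at the second categorical level.

The proof also applies to rigid $2$-categories that are not linear, such as $2$-categories of bordisms. An $n$-dimensional \emph{topological field theory} is a symmetric monoidal functor from closed $(n-1)$-manifolds and $n$-dimensional bordisms to $\sVec$. A \emph{once-extended} theory takes values in $2\sVec$ and is also defined on closed $(n-2)$-manifolds. Extended theories are far more tractable. In dimension three, for example, those with values in $2\Vc$ are classified by modular categories \cite{BDSV,Lim}, whereas Juh\'asz's description of non-extended theories involves the mapping class groups of all genera \cite{Juh}. Reutter observed in dimension four that unitary theories and once-extended theories share a semisimplicity property \cite{Reu}. We show that the first class is contained in the second.

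\begin{theorem}\label{thm:locality}
Let $Z$ be a topological field theory of dimension $n\geq2$, with any tangential structure.
\begin{enumerate}
\item Up to equivalence, $Z$ has at most one extension to a once-extended theory.
\item If $Z$ is unitary, then it has one.
\item If $Z$ is oriented, then it has one if and only if the algebra $Z(Y\times S^1)$ is semisimple for every closed oriented $(n-2)$-manifold $Y$.
\item If $Z$ is oriented and unitary, and its state spaces are purely even, then it has an extension with values in $2\Vc$.
\end{enumerate}
\end{theorem}

\begin{remark}
McNamara and Wang recently proved that a unitary field theory is determined by its partition function on closed manifolds \cite[Theorem 1.1]{MW}. By Theorem~\ref{thm:locality}, those numbers also determine the categories attached to $(n-2)$-manifolds, together with all their gluing laws. We do not extend beyond codimension two; see \S\ref{sec:outlook}.
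\end{remark}

\subsection{Structure of the proof}

Section~\ref{sec:general} treats an arbitrary rigid symmetric monoidal $2$-category $\cB$ with a symmetric monoidal functor $\omega:\Omega\cB\to\sVec$. In \S\ref{sec:basechange} we change scalars along $\omega$. In \S\ref{sec:criterion} we isolate one condition, that coevaluations become separable, and show that it breaks every object into invertible pieces. In \S\ref{sec:picard} the extension problem then becomes a question about maps of spectra, which always has a unique solution. The input there is the known identification of the Picard spectrum of $2\sVec$ with a truncation of the Brown--Comenetz dual of the sphere; compare the use of that spectrum in \cite{FH}.

It remains to verify separability. Section~\ref{sec:main} derives it from exactness, which proves the Main Theorem. This step is an intrinsic form of theorems of Tillmann \cite{Til} and Stefanich \cite{Ste} on dualizable linear categories. Here the objects are not given as categories, and the argument takes place inside $\cC$. Section~\ref{sec:tft} derives separability from positivity and proves Theorem~\ref{thm:locality}.

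\subsection{Minimal modular extensions without pseudo-unitarity}

A braided fusion category is \emph{slightly degenerate} if its M\"uger centre is $\sVec$. We call it \emph{super-modular} if it also carries a ribbon structure. The main theorem of \cite{JFR} embeds every slightly degenerate category in a nondegenerate one of twice its Frobenius--Perron dimension. Such an embedding is a \emph{minimal nondegenerate extension}, and it is a \emph{minimal modular extension} if the ribbon structure extends as well. The existence of the latter, which goes back to M\"uger and appears as a conjecture in \cite{16fold}, was obtained in \cite[\S1.3]{JFR} for pseudo-unitary categories. The general case was left open there, and is recorded as open in \cite[\S2.3]{Atlas}.

\begin{theorem}\label{thm:supermodular}
Every super-modular category admits a minimal modular extension.
\end{theorem}

The proof, in Section~\ref{sec:ribbon}, starts from the theorem of \cite{JFR} and is independent of the Main Theorem.

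\section{Rigid symmetric 2-categories and change of scalars}\label{sec:general}

\subsection{Conventions}\label{sec:conventions}

A $2$-category is a bicategory, and we suppress coherence cells. We write $\boxtimes$ for the tensor product, juxtaposition or $\circ$ for horizontal composition, and $\cdot$ for vertical composition. The right adjoint of $f:X\to Y$ is $f^R$, with counit $\varepsilon_f:ff^R\Rightarrow\id_Y$.

A linear $2$-category is \emph{Karoubi complete} if its hom-categories are additive and idempotent complete, it has finite direct sums of objects, and its separable monads split. Every linear $2$-category has a Karoubi completion, with the expected universal property \cite[Appendix A]{DR}, \cite{GJF}. The completion inherits symmetric monoidal structures and rigidity. In a Karoubi complete $2$-category, a decomposition of the unit of $\End(\id_X)$ into orthogonal idempotents gives a direct sum decomposition of $X$ \cite[Proposition 1.3.16]{DR}.

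We use the following description of $2\sVec$ from \cite[\S2.1]{JFR}. It is the Karoubi completion of the one-object $2$-category with endomorphisms $\sVec$. Its hom-categories are semisimple. It has two simple objects, the unit $I$ and the Clifford algebra $C$, and $C\boxtimes C\simeq I$. Write $e\in\sVec$ for the odd line. The self-braiding of $C$ is $e$, and the self-braiding of $e$ is $-1$.

\subsection{Change of scalars}\label{sec:basechange}

Let $\cB$ be a rigid symmetric monoidal $2$-category, not necessarily linear. The category $\Omega\cB$ acts on each hom-category by $(v,f)\mapsto v\boxtimes f$. Composition and tensor product are bilinear for this action. Duality turns $f:X\to Y$ into a $1$-morphism $\hat f:I\to X^\vee\boxtimes Y$, and turns $v\boxtimes f$ into $\hat f\circ v$. For parallel $1$-morphisms $f,g$, put
\[
[f,g]:=\hat f^R\circ\hat g\in\Omega\cB .
\]
This is an internal hom, since by adjunction
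\begin{equation}\label{eq:internal}
\Hom(v,[f,g])\cong\Hom(v\boxtimes f,g).
\end{equation}
The formula for $[f,g]$ shows that the canonical maps
\begin{equation}\label{eq:kunneth}
v\otimes[f,g]\to[f,v\boxtimes g],\qquad [f,g]\otimes[f',g']\to[f\boxtimes f',g\boxtimes g']
\end{equation}
are isomorphisms.

Write $c_X=\widehat{\id_X}:I\to X^\vee\boxtimes X$ for the coevaluation, and put
\[
E_X:=[\id_X,\id_X]=c_X^R\,c_X .
\]
This is an algebra in $\Omega\cB$, whose multiplication is that of the monad $c_X^Rc_X$. It is commutative by the Eckmann--Hilton argument. We have $E_{X^\vee}\cong E_X$, and \eqref{eq:kunneth} gives $E_{X\boxtimes Y}\cong E_X\otimes E_Y$ as algebras.

Now let $\omega:\Omega\cB\to\sVec$ be symmetric monoidal. Keep the objects and $1$-morphisms of $\cB$, and take $\omega[f,g]$ as the super vector space of $2$-morphisms from $f$ to $g$. By \eqref{eq:internal}, its elements are represented by pairs
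\[
(\alpha:v\boxtimes f\Rightarrow g,\ \ \xi\in\omega(v)),
\]
where a morphism $v'\to v$ may be moved from one entry to the other. Each of the three products of $2$-morphisms is defined by taking that product of the $\alpha$'s, moving the scalars to the front, and tensoring the $\xi$'s. The coherence cells are those of $\cB$. They are natural for the new $2$-morphisms because they are $\Omega\cB$-linear, and they satisfy the axioms because they do so in $\cB$. The result is a symmetric monoidal $2$-category whose hom-categories are enriched in $\sVec$.

\begin{definition}
Let $\cB_\omega$ be obtained from this $2$-category by adjoining parity shifts of $1$-morphisms, keeping the even $2$-morphisms, and Karoubi completing.
\end{definition}

It is rigid, and there is a symmetric monoidal $2$-functor $\cB\to\cB_\omega$, which is linear if $\cB$ and $\omega$ are. For scalars $v,w$ we have $\omega[v,w]=\omega(v)^*\otimes\omega(w)$. Hence $\Omega\cB_\omega=\sVec$, and the induced functor on scalars is $\omega$. Internal homs in $\cB_\omega$ are super vector spaces, and for $f,g$ coming from $\cB$ the internal hom is $\omega[f,g]$.

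An \emph{extension} of $\omega$ is a symmetric monoidal $2$-functor $F:\cB\to2\sVec$ with a monoidal isomorphism $\Omega F\cong\omega$.

\begin{lemma}\label{lem:universal}
Extensions of $\omega$ correspond to linear symmetric monoidal $2$-functors $\cB_\omega\to2\sVec$ which are identified with the identity on scalars. Such a $2$-functor induces isomorphisms on internal homs.
\end{lemma}

\begin{proof}
A symmetric monoidal $2$-functor preserves duals and adjoints, and hence internal homs. This proves the second assertion. Given an extension $F$, a factorization through $\cB_\omega$ must send $(\alpha,\xi)$ to $F(\alpha)\cdot(\xi\boxtimes\id_{Ff})$. This rule is the isomorphism $\omega[f,g]\cong[Ff,Fg]$, and it respects the three products by their definition. It extends uniquely to parity shifts and to the Karoubi completion.
\end{proof}

\subsection{Separable coevaluations}\label{sec:criterion}

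\begin{definition}
A $1$-morphism $f:X\to Y$ is \emph{separable} if there is $\nu:\id_Y\Rightarrow ff^R$ such that $\varepsilon_f\cdot\nu\in\End(\id_Y)$ acts invertibly on $f$.
\end{definition}

Separability is preserved by all $2$-functors.

\begin{theorem}\label{thm:criterion}
For $\cB$ and $\omega$ as above, the following are equivalent.
\begin{enumerate}
\item The functor $\omega$ has an extension.
\item For every $X\in\cB$, the coevaluation $c_X$ is separable in $\cB_\omega$.
\item Every $X\in\cB$ is a finite direct sum of invertible objects in $\cB_\omega$.
\end{enumerate}
When they hold, the extension is unique up to equivalence, and each $\omega(E_X)$ is a product of copies of $k$.
\end{theorem}

\begin{proof}[Proof that $(1)\Rightarrow(2)\Rightarrow(3)$]
Every $1$-morphism $f$ of $2\sVec$ is separable. Indeed, by semisimplicity there is $\nu$ with $\varepsilon_f\cdot\nu\cdot\varepsilon_f=\varepsilon_f$, and the triangle identity shows that $\varepsilon_f\cdot\nu$ acts as the identity on $f$. By Lemma~\ref{lem:universal}, an extension gives a $2$-functor $\cB_\omega\to2\sVec$ which is bijective on $2$-morphisms, so it reflects separability. Thus (1) implies (2).

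Assume (2), and work in $\cB_\omega$. Put $c=c_X$ and $E=c^Rc$. Choose $\nu$ as in the definition, and put $z=\varepsilon_c\cdot\nu$. The multiplication of $E$ is $c^R\varepsilon_c c$. The $2$-morphism $c^R\nu c$ is a bimodule map $E\to E\otimes E$, and its composite with the multiplication is the invertible map $c^Rzc$. So $E$ is a separable, hence semisimple, superalgebra. It is supercommutative, so its odd part generates a nilpotent ideal and must vanish. Therefore $E\cong k^m$.

Accordingly $X=\bigoplus_iX_i$ with $E_{X_i}=k$. Put $Y_i=X_i^\vee\boxtimes X_i$ and $c_i=c_{X_i}:I\to Y_i$, so that $c=\bigoplus_ic_i$. The unit $\id_I\Rightarrow c_i^Rc_i=k$ is invertible.

Since $E_{Y_i}=k\otimes k=k$, the element $z$ acts on the summand $Y_i$ of $X^\vee\boxtimes X$ by a scalar. That scalar is nonzero, because $z$ acts invertibly on $c_i\neq0$. The $Y_i$-component of $\nu$ therefore gives a section of $\varepsilon_{c_i}$. Write $c_ic_i^R=\id_{Y_i}\oplus K$, where $K$ is the kernel of the counit. As the unit is invertible, the triangle identity gives $K\circ c_i=0$. But $K$ is a summand of $K\circ c_ic_i^R$, so $K=0$. Hence $c_i$ is an equivalence, and $X_i$ is invertible.
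\end{proof}

\subsection{The Picard spectrum}\label{sec:picard}

The invertible objects, $1$-morphisms and $2$-morphisms of a symmetric monoidal $2$-category $\cD$ form its Picard $2$-groupoid $\Pic(\cD)$. Picard $2$-groupoids model spectra with homotopy groups in degrees $0,1,2$ \cite{GJO}, and we pass freely between the two. Self-braiding corresponds to multiplication by the Hopf element $h\in\pi_1\mathbb S$.

Since $k^\times$ is divisible, there is a spectrum $\mathbb I$ with $[T,\mathbb I]=\Hom(\pi_0T,k^\times)$ naturally in the spectrum $T$ \cite{BC}. Thus
\begin{equation}\label{eq:BC}
\pi_j\Map(T,\Sigma^2\mathbb I)=\Hom(\pi_{2-j}T,k^\times).
\end{equation}

\begin{lemma}\label{lem:picard}
The spectrum $\Pic(2\sVec)$ is the connective cover of $\Sigma^2\mathbb I$.
\end{lemma}

\begin{proof}
The identity of $\pi_2\Pic(2\sVec)=k^\times$ classifies a map to $\Sigma^2\mathbb I$. On $\pi_j$ this map sends $x$ to the homomorphism $\pi_{2-j}\mathbb S\to k^\times$ given by $s\mapsto sx$. The groups $\pi_1\mathbb S$ and $\pi_2\mathbb S$ have order two and are generated by $h$ and $h^2$. By \S\ref{sec:conventions}, $he=-1$ and $h^2C=-1$. So the map is an isomorphism on $\pi_0$, $\pi_1$ and $\pi_2$.
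\end{proof}

\begin{proof}[Proof of $(3)\Rightarrow(1)$ and of uniqueness in Theorem~\ref{thm:criterion}]
Put $\cD=\cB_\omega$. It contains $2\sVec$ as the Karoubi completion of the full sub-$2$-category on $I$. Let $\cP\subset\Pic(\cD)$ consist of the invertible objects with trivial self-braiding, and put $A=\pi_0\cP$. The self-braiding of an invertible object is either trivial or $e$. Hence every invertible object has the form $L$ or $L\boxtimes C$ with $L\in\cP$. By (3), $\cD$ is the Karoubi completion of its full sub-$2$-category $\cD_0$ on the objects of $\cP$.

Suppose that $L\in\cP$ and that $f:I\to L$ is nonzero. The counit $ff^R\Rightarrow\id_L$ is a nonzero map to a simple object of $\End(L)\simeq\sVec$, so it has a section. Thus $L$ is the splitting of the separable monad $f^Rf$, and lies in $2\sVec$. Having trivial self-braiding, it is equivalent to $I$. It follows that for $L,L'\in\cP$ the category $\Hom(L,L')$ is zero unless $L\simeq L'$, in which case it is equivalent to $\sVec$.

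In either case $\Hom(L,L')$ is semisimple, and its simple objects and their isomorphisms form the groupoid $\cP(L,L')$. A linear functor from $\Hom(L,L')$ to an additive linear category is therefore the same as a $k^\times$-equivariant functor from $\cP(L,L')$. The same holds for multilinear functors and for natural isomorphisms. So linear symmetric monoidal $2$-functors $\cD_0\to2\sVec$ are the same as maps $\cP\to\Pic(2\sVec)$ which are the identity on $\pi_2=k^\times$. The restriction to scalars is the restriction to $\tau_{\geq1}\cP$, which equals $\tau_{\geq1}\Pic(2\sVec)$.

By Lemmas~\ref{lem:universal} and~\ref{lem:picard}, the extensions of $\omega$ form the fibre of
\[
\Map(\cP,\Sigma^2\mathbb I)\to\Map(\tau_{\geq1}\cP,\Sigma^2\mathbb I)
\]
over the canonical map. By \eqref{eq:BC} this restriction is an isomorphism on $\pi_0$ and $\pi_1$. On $\pi_2$ it is $\Hom(A,k^\times)\to0$. The fibre is therefore a $K(\Hom(A,k^\times),2)$, and in particular is nonempty and connected.
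\end{proof}

\begin{remark}
The map $\cP\to\Pic(2\sVec)$ preserves self-braidings, so it retracts $\cP$ onto $\tau_{\geq1}\cP$. Hence $\cB_\omega$ is the untwisted $2$-category $2\sVec[A]$ of $A$-graded super $2$-vector spaces. For a field theory, $\Hom(A,k^\times)$ plays the role of the group of one-form symmetries.
\end{remark}

\section{Proof of the Main Theorem}\label{sec:main}

Let $\cC$ be a symmetric tensor $2$-category. We will show that its coevaluations are separable before any change of scalars.

Composition with a fixed $1$-morphism has adjoints on both sides, so it is exact. In particular the functors $[f,-]$ are exact. For each object $Y$, the category $\End(Y)$ is a multitensor category, so its unit $\id_Y$ is a direct sum of pairwise nonisomorphic simple objects \cite[Theorem 4.3.8]{EGNO}. Thus every subobject of $\id_Y$ is the image of an idempotent of $\End(\id_Y)$.

\subsection{The support of a 1-morphism}

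\begin{lemma}\label{lem:support}
Let $f:X\to Y$ be a $1$-morphism. Let $p\subset\id_Y$ be the image of $\varepsilon_f$, and let $\pi$ be the corresponding idempotent. Then $\pi$ acts as the identity on $f$, and
\[
ff^Rff^R\rightrightarrows ff^R\longrightarrow p
\]
is a coequalizer, where the parallel arrows are $\varepsilon_fff^R$ and $ff^R\varepsilon_f$.
\end{lemma}

\begin{proof}
We have $(1-\pi)\cdot\varepsilon_f=0$. By the triangle identities, $1-\pi$ acts as zero on both $f$ and $f^R$.

The map $ff^R\to p$ is surjective, so it remains to show that the homology $H$ at $ff^R$ vanishes. After composing on the right with $f$, the diagram becomes the usual split coequalizer of an adjunction. By exactness, $H\circ f=0$. Since $H$ is a subquotient of $ff^R$, the idempotent $1-\pi$ acts as zero on it from the right, so $H\cong H\circ p$. By exactness again, $H\circ p$ is a quotient of $H\circ ff^R=0$.
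\end{proof}

\subsection{The algebras $E_X$ are separable}

\begin{lemma}\label{lem:ideals}
Every ideal $J\subset E_Y$ has the form $\pi E_Y$ for an idempotent $\pi\in\Hom(\id_I,E_Y)=\End(\id_Y)$.
\end{lemma}

\begin{proof}
Under \eqref{eq:internal}, the inclusion of $J$ corresponds to a $2$-morphism $J\boxtimes\id_Y\Rightarrow\id_Y$. Its image is the image of an idempotent $\pi$. Apply the exact functor $[\id_Y,-]$. By \eqref{eq:kunneth} the result is the multiplication $J\otimes E_Y\to E_Y$, which therefore has image $\pi E_Y$. Since $J$ is an ideal, that image is $J$.
\end{proof}

\begin{proposition}\label{prop:separable}
For every $X\in\cC$, the algebra $E_X$ and the $1$-morphism $c_X$ are separable.
\end{proposition}

\begin{proof}
Write $E=E_X$ and $c=c_X$. Since $E$ is commutative, the kernel of the multiplication is an ideal of $E\otimes E\cong E_{X\boxtimes X}$. By Lemma~\ref{lem:ideals} it is generated by an idempotent. The multiplication restricts to an isomorphism on the complementary ideal, and its inverse is a bimodule section. So $E$ is separable.

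The coequalizer of Lemma~\ref{lem:support} for $f=c$ is the relative tensor product $c\otimes_Ec^R$. Because $E$ is separable, the projection $cc^R\to c\otimes_Ec^R\cong p$ has a section. Let $\nu$ be the projection $\id_{X^\vee\boxtimes X}\to p$ followed by this section. Then $\varepsilon_c\cdot\nu$ is the idempotent with image $p$, which acts as the identity on $c$.
\end{proof}

\subsection{Exactness and faithfulness}

\begin{proof}[Proof of the Main Theorem]
Let $\omega$ be a fibre functor on $\Omega\cC$. By Proposition~\ref{prop:separable}, every coevaluation is separable in $\cC$, and hence in $\cC_\omega$. Theorem~\ref{thm:criterion} provides an extension $F$, unique up to equivalence. It is linear, and $[Ff,Fg]\cong\omega[f,g]$.

The map $\Hom(f,g)=\Hom(\id_I,[f,g])\to\omega[f,g]$ is injective because $\omega$ is faithful. So $F$ is faithful on hom-categories. Let $0\to g'\to g\to g''\to0$ be exact, and put $f=g'\oplus g\oplus g''$. Applying $[Ff,F-]\cong\omega[f,-]$ gives an exact sequence. The target hom-category is semisimple, and every simple summand of $Fg'$, $Fg$ or $Fg''$ occurs in $Ff$. Hence $0\to Fg'\to Fg\to Fg''\to0$ is exact.

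Conversely, a fibre $2$-functor restricts to a fibre functor on scalars. The last assertion now follows from Deligne's theorem.
\end{proof}

\section{Topological field theories}\label{sec:tft}

\subsection{Existence and uniqueness of the extension}

Fix $n\geq2$ and a tangential structure. Let $\cB$ be the symmetric monoidal $2$-category of closed $(n-2)$-manifolds, $(n-1)$-dimensional bordisms, and $n$-dimensional bordisms with corners, all carrying that structure \cite{SP}. It is rigid. A topological field theory is a symmetric monoidal functor $Z:\Omega\cB\to\sVec$, and the once-extended theories restricting to it are its extensions in the sense of \S\ref{sec:basechange}.

The construction of $\cB_Z$ has a simple picture. The closed manifold $[f,g]$ is the boundary of any bordism with corners from $f$ to $g$. A pair $(\alpha,\xi)$ is such a bordism with some holes cut out of its interior and a state inserted on their boundary.

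Unitarity is defined for tangential structures with a reflection, such as orientations, spin structures and the other symmetry types of \cite{FH}. Reflection is a local operation. It sends a bordism with corners $W:f\Rightarrow g$ to $W^\dagger:g\Rightarrow f$, compatibly with both compositions. A theory is \emph{unitary} if it takes values in super Hilbert spaces, with unitary monoidal structure, and $Z(W^\dagger)$ is the adjoint of $Z(W)$ for every bordism $W$ between closed manifolds.

\begin{proof}[Proof of Theorem~\ref{thm:locality}, parts (1)--(3)]
Part (1) is the uniqueness in Theorem~\ref{thm:criterion}. For the other parts, fix a closed $(n-2)$-manifold $Y$, and write $c=c_Y$ and $\varepsilon=\varepsilon_c$.

(2) Take $\nu=\varepsilon^\dagger$. The multiplication of $c^Rc$ is the bordism $\mu=c^R\varepsilon c$, and its reflection is $\mu^\dagger=c^R\nu c$. The linear map $Z(\mu)$ is surjective, because the algebra has a unit. Therefore
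\[
Z\bigl(c^R(\varepsilon\cdot\nu)c\bigr)=Z(\mu)Z(\mu)^\dagger
\]
is invertible. This operator on $Z[c,c]$ is multiplication by the endomorphism of $c$ that $\varepsilon\cdot\nu$ induces. So that endomorphism is invertible in $\cB_Z$, and $c$ is separable there. Theorem~\ref{thm:criterion} applies.

(3) For orientations, $E_Y$ is $Y\times S^1$, with the multiplication given by $Y$ times a pair of pants. If $Z$ extends, then $Z(E_Y)$ is semisimple by Theorem~\ref{thm:criterion}.

Conversely, suppose that all these algebras are semisimple. For parallel bordisms $f,g$, the manifold $[g,f]$ is $[f,g]$ with its orientation reversed. So there is a perfect pairing $Z[f,g]\otimes Z[g,f]\to k$, which glues two bordisms along their entire boundary. We may glue along $f$ first, so the pairing factors through the composition map to $Z[g,g]$. Hence for every nonzero $2$-morphism $\alpha:f\Rightarrow g$ in $\cB_Z$ there is $\beta:g\Rightarrow f$ with $\alpha\cdot\beta\neq0$.

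The algebra $Z(E_{Y^\vee\boxtimes Y})$ is a product of copies of $k$. Let $\pi_1,\dots,\pi_m$ be those of its primitive idempotents which act nontrivially on $c$. By the triangle identity, $\pi_i\cdot\varepsilon\neq0$. Choose $\beta_i$ with $\pi_i\cdot\varepsilon\cdot\beta_i\neq0$, and rescale it so that this composite equals $\pi_i$. For $\nu=\sum_i\beta_i\cdot\pi_i$ we get $\varepsilon\cdot\nu=\sum_i\pi_i$, which acts as the identity on $c$. So $c$ is separable.
\end{proof}

\subsection{The Klein invariant as the obstruction to bosonic extensions}

We recall some constructions from \cite[\S\S3.2--3.4]{JFR}. For an object $X$ of a rigid symmetric monoidal $2$-category, the scalar $\eta(X)$ is the composite of coevaluation, braiding and evaluation. It is functorial for isomorphism classes of $1$-morphisms, and there is a natural isomorphism $\fl:\eta(X^\vee)\to\eta(X)$. The \emph{Klein invariant} of a self-duality $r:X\to X^\vee$ is
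\[
\kappa(X,r)=\tr(\fl\cdot\eta(r)).
\]
These constructions are preserved by symmetric monoidal $2$-functors. In $2\sVec$ one has $\kappa(I,\id)=1$ and $\kappa(I,e)=-1$. In the symmetric setting $\eta$ is the usual dimension functor, and is monoidal and additive.

Return to a general $\cB$, and suppose that $\omega$ takes values in $\Vc$ and has an extension to $2\sVec$. Construct $\cB^0_\omega$ as before, but without adjoining parity shifts, so that its scalars are $\Vc$. The arguments of \S\S\ref{sec:criterion}--\ref{sec:picard} show that $\cB^0_\omega$ is generated by its invertible objects, with hom-categories $0$ or $\Vc$ between them. Its Picard spectrum $\cP^0$ has $\pi_1=0$ and $\pi_2=k^\times$. Put $A^0=\pi_0\cP^0$. If $a=[L]\in A^0$ satisfies $2a=0$, then $L$ has a self-duality $r$, unique up to isomorphism, and we set $\kappa(a)=\kappa(L,r)$.

\begin{proposition}\label{prop:klein}
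We have $\kappa(a)=\pm1$. The functor $\omega$ has an extension with values in $2\Vc$ if and only if $\kappa(a)=1$ whenever $2a=0$.
\end{proposition}

\begin{proof}
As in \S\ref{sec:picard}, an extension with values in $2\Vc$ is a map from $\cP^0$ to $\Pic(2\Vc)=\Sigma^2Hk^\times$ which is the identity on $\pi_2$. Let $\Phi:\cP^0\to\Pic(2\sVec)$ be the map given by the super extension. By \eqref{eq:BC} it is the only map that is the identity on $\pi_2$, so the question is whether it lifts to $\Sigma^2Hk^\times$.

Since $\pi_1\cP^0=0$, all self-braidings are trivial, so $\Phi$ lands in $\tau_{\geq1}\Pic(2\sVec)$. The quotient of this spectrum by $\Sigma^2Hk^\times$ is $\Sigma H\bZ_2$. The obstruction to lifting is therefore a class in $[\cP^0,\Sigma H\bZ_2]=\Ext(A^0,\bZ_2)$. It is the class of the extension
\[
0\to\bZ_2\to\widetilde A\to A^0\to0,
\]
where $\widetilde A$ is the group of objects $L$ equipped with an equivalence $\Phi(L)\simeq I$.

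Such an extension splits if and only if the generator of $\bZ_2$ is not divisible by $2$ in $\widetilde A$. Equivalently, $2\tilde a=0$ for every lift $\tilde a$ of an element $a$ with $2a=0$. Choose $L$, $r$ and $\Phi(L)\simeq I$ representing $\tilde a$. Then $\Phi(r)$ becomes a self-duality of $I$, which is $\id$ if $2\tilde a=0$ and $e$ otherwise. Since $\kappa(L,r)=\kappa(I,\Phi(r))$, this Klein invariant is $1$ in the first case and $-1$ in the second.
\end{proof}

The $2$-category $2\Vc^\tau[\bZ_2]$ of \cite{JFR} shows that the obstruction can be nonzero. Positivity rules this out for field theories.

\begin{proof}[Proof of Theorem~\ref{thm:locality}, part (4)]
For a closed oriented $(n-2)$-manifold $Y$ we have $\eta(Y)=Z(Y\times S^1)$. Let $\delta_Y:\eta(Y)\to\bC$ be the functional $Z(Y\times D^2)$. It is multiplicative under disjoint union, and
\begin{equation}\label{eq:flip}
\delta_{Y^\vee}=\delta_Y\cdot\fl .
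\end{equation}
Indeed, both sides are obtained by applying $Y\times-$ to $2$-morphisms of the two-dimensional oriented bordism $2$-category. There $\fl$ is an invertible bordism between circles, hence a cylinder, and both sides are the disc.

Let $M:\emptyset\to Y$ be a bordism. The algebra $Z[M,M]$ carries the functional $t=Z(M\times[0,1])$, and $t(\beta\cdot\alpha)$ is the perfect pairing used in part (3). So $t$ is cyclic. Reflection gives an involution with $t(\alpha^*\cdot\alpha)=\|\alpha\|^2$. Thus $Z[M,M]$ is a finite-dimensional $C^*$-algebra with a faithful trace, and $t(\pi)>0$ for every nonzero idempotent $\pi$. If $u$ is the summand of $M$ cut out by $\pi$, then $\eta(u)$ is $M\times S^1$ with $\pi$ inserted. Capping off with $Y\times D^2$ gives
\begin{equation}\label{eq:positive}
\delta_Y\cdot\eta(u)=t(\pi)>0 .
\end{equation}

Every invertible object $L$ of $\cB_Z^0$ is equivalent to a summand of some manifold $Y$. Suppose that $r:L\to L^\vee$ is a self-duality, and define $u:I\to L\boxtimes L$ by $c_L=(r\boxtimes\id_L)\circ u$. Both $u$ and $c_L$ are simple objects of semisimple hom-categories, so each is a summand of a bordism. Since $\eta(L)$ is one-dimensional, \eqref{eq:flip} gives
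\[
(\delta_{Y^\vee}\otimes\delta_Y)\cdot\eta(c_L)=\kappa(L,r)\,(\delta_Y\otimes\delta_Y)\cdot\eta(u).
\]
By \eqref{eq:positive}, $\kappa(L,r)$ is a ratio of positive numbers. So it equals $1$, and Proposition~\ref{prop:klein} applies.
\end{proof}

\section{Ribbon structures on minimal extensions}\label{sec:ribbon}

We prove Theorem~\ref{thm:supermodular}. In this section $\cB$ is a super-modular category with twist $\theta$ and transparent fermion $e$, so that $\theta_e=\pm1$. By the main theorem of \cite{JFR} there is a minimal nondegenerate extension $\cM=\cB\oplus\cM_1$. Here $\cM_1$ consists of the objects whose full braiding with $e$ is $-1$.

If $\cN=\sVec\oplus\cN_1$ is a minimal nondegenerate extension of $\sVec$, let $\cM*\cN$ be the category of local modules over the algebra $I\oplus(e\boxtimes e)$ in $\cM\boxtimes\cN$. This is again a minimal nondegenerate extension of $\cB$, with odd part $\cM_1\boxtimes_{\sVec}\cN_1$ \cite{LKW}, \cite[\S3.5]{DMNO}.

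\begin{lemma}\label{lem:vortex}
We may choose $\cM$ so that some simple $x\in\cM_1$ has $e\otimes x\not\cong x$.
\end{lemma}

\begin{proof}
If there is no such $x$, then the $\sVec$-module category $\cM_1$ is a sum of copies of $C$. Let $\cN$ be an Ising category, so that $\cN_1=C$. Since $C\boxtimes C\simeq I$, the odd part of $\cM*\cN$ is a sum of copies of the free module category $\sVec$.
\end{proof}

Fix such an $\cM$. A \emph{balancing} is a natural automorphism $\theta$ of the identity functor with $\theta_{x\otimes y}=(\theta_x\otimes\theta_y)\cdot\beta_{y,x}\cdot\beta_{x,y}$, where $\beta$ is the braiding. It is a ribbon structure if also $\theta_{x^*}=\theta_x$ for all simple $x$. Through the Drinfeld morphism, balancings correspond to monoidal isomorphisms from the identity to the double dual functor $D$ \cite[\S8.10]{EGNO}. The functor $D$ is braided and fixes isomorphism classes of objects.

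The next argument is close to Luo and Tian's theorem that lifts of autoequivalences to $\cM$ are unique up to attaching the fermion \cite{LT}.

\begin{lemma}\label{lem:balancing}
The balancing of $\cB$ extends to $\cM$.
\end{lemma}

\begin{proof}
Let $L=\bigoplus_xx\boxtimes x^*$ be the canonical Lagrangian algebra in $\cM\boxtimes\cM^{\mathrm{rev}}$, and put $L'=(D\boxtimes\id)(L)$. Morphisms $L\to L'$ are natural transformations $\id\Rightarrow D$, and algebra maps are the monoidal ones. Write $L=R\oplus L_1$ and $L'=R'\oplus L_1'$ according to whether $x$ lies in $\cB$ or $\cM_1$. The balancing of $\cB$ is an algebra isomorphism $R\cong R'$, and we use it to identify these algebras. We must extend it to an isomorphism $L\cong L'$.

The category $\cK$ of local $R$-modules has dimension $\FP(\cM)^2/\FP(\cB)^2=4$ \cite[Corollary 3.32]{DMNO}. It contains the modules
\[
R,\qquad(e\boxtimes I)\otimes R,\qquad L_1,\qquad(e\boxtimes I)\otimes L_1,
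\]
each of Frobenius--Perron dimension one over $R$. Their underlying objects are pairwise nonisomorphic; for the last two this is Lemma~\ref{lem:vortex}. So they are all the simple objects of $\cK$.

The module $L_1'$ is local, has dimension one over $R$, and has the same underlying object as $L_1$. Hence $L_1'\cong L_1$ as $R$-modules. The two multiplications $L_1\otimes_RL_1\to R$ are both nonzero, so they differ by a scalar. Rescaling the isomorphism by a square root of that scalar makes it an algebra map.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:supermodular}]
Extend $\theta$ by Lemma~\ref{lem:balancing}. The ratios $\theta_{x^*}/\theta_x$ define a monoidal automorphism of the identity of $\cM$ which is trivial on $\cB$. So they take a constant value $\chi=\pm1$ on $\cM_1$. If $\chi=1$, then $\cM$ is ribbon and nondegenerate, and we are done. Assume that $\chi=-1$.

We first show that $\theta_e=1$. Let $d_x$ and $S_{x,y}$ be the left traces of $\id_x$ and of $\beta_{y,x}\cdot\beta_{x,y}$ for the pivotal structure given by $\theta$. Then $d$ is a character of the Grothendieck ring with every $d_x\neq0$. The matrix $S$ is the $\widetilde S$-matrix of \cite[\S2.8]{DGNO} with rescaled rows and columns, so it is invertible by nondegeneracy \cite[Proposition 3.7]{DGNO}. Taking the trace of the balancing equation gives $\theta_x\theta_yS_{x,y}=\sum_zN_{xy}^z\theta_zd_z$. Since $\sum_xN_{xy}^zd_{x^*}=d_yd_{z^*}$, we obtain
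\[
\sum_xd_{x^*}\theta_xS_{x,y}=\theta_y^{-1}d_y\,G,\qquad\text{where}\quad G=\sum_zd_zd_{z^*}\theta_z .
\]
As $S$ is invertible, $G\neq0$. Because $\chi=-1$, the substitution $z\mapsto z^*$ shows that the terms of $G$ from $\cM_1$ sum to zero. If $\theta_e=-1$, then the substitution $z\mapsto e\otimes z$ shows that the terms from $\cB$ also sum to zero, a contradiction. So $\theta_e=1$.

Now let $\cN$ be the pointed braided category on $\bZ_4$ with quadratic form $q(j)=\zeta^{j^2}$, where $\zeta$ is a primitive eighth root of unity. It is a minimal nondegenerate extension of $\sVec$, with fermion $j=2$. Give it the balancing $\theta_j=\zeta^{2j}q(j)$. Then $\theta_2=1$ and $\theta_3=-\theta_1$.

The centralizer of $e\boxtimes e$ in $\cM\boxtimes\cN$ is $(\cB\boxtimes\sVec)\oplus(\cM_1\boxtimes\cN_1)$. On it the product balancing is a ribbon structure, since the two signs cancel. The algebra $I\oplus(e\boxtimes e)$ has trivial twist, so this ribbon structure descends to $\cM*\cN$ \cite{KO}. It restricts to the given one on $\cB$. Hence $\cM*\cN$ is a minimal modular extension.
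\end{proof}

\section{Outlook: higher codimension and positive characteristic}\label{sec:outlook}

Three questions are not settled here.

First, Deligne's theorem also identifies a category of moderate growth with the representations of an affine supergroup. We have shown that the space of extensions of a fibre functor is a $K(\Hom(A,k^\times),2)$. This suggests that $\cC$ consists of $2$-representations of an extension of the supergroup of $\Omega\cC$ by the delooping of the Cartier dual of $A$. A proof would need a descent theory for $2$-categories that we have not developed.

Second, one would like to continue Theorem~\ref{thm:locality} into higher codimension. The argument cannot simply be repeated. Objects of a symmetric $3$-category need not be sums of invertible ones, and the Witt group of nondegenerate braided fusion categories enters. The enlarged target constructed by Freed, Scheimbauer and Teleman \cite{FST} is the natural candidate for the next step.

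Third, Proposition~\ref{prop:separable} does not use the characteristic of $k$. What a version of the Main Theorem in positive characteristic still requires is an analogue of \S\ref{sec:picard} for the Verlinde categories, which replace $\sVec$ there.

\begin{thebibliography}{DMNO13}

\bibitem[BDSV15]{BDSV} B. Bartlett, C. L. Douglas, C. J. Schommer-Pries and J. Vicary, \emph{Modular categories as representations of the 3-dimensional bordism 2-category}, arXiv:1509.06811.

\bibitem[BCPT26]{Atlas} J. Berean-Dutcher, C. C\'ordova, J. Parra-Martinez and R. Tuddenham, \emph{The Anyon Atlas}, arXiv:2610.25439.

\bibitem[BC76]{BC} E. H. Brown and M. Comenetz, \emph{Pontrjagin duality for generalized homology and cohomology theories}, Amer. J. Math. 98 (1976).

\bibitem[BGH+17]{16fold} P. Bruillard, C. Galindo, T. Hagge, S.-H. Ng, J. Y. Plavnik, E. C. Rowell and Z. Wang, \emph{Fermionic modular categories and the 16-fold way}, J. Math. Phys. 58 (2017).

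\bibitem[DMNO13]{DMNO} A. Davydov, M. M\"uger, D. Nikshych and V. Ostrik, \emph{The Witt group of non-degenerate braided fusion categories}, J. Reine Angew. Math. 677 (2013).

\bibitem[DY23]{DY} T. D. D\'ecoppet and M. Yu, \emph{Gauging noninvertible defects: a 2-categorical perspective}, Lett. Math. Phys. 113 (2023).

\bibitem[Del02]{Del} P. Deligne, \emph{Cat\'egories tensorielles}, Mosc. Math. J. 2 (2002).

\bibitem[DR18]{DR} C. L. Douglas and D. Reutter, \emph{Fusion 2-categories and a state-sum invariant for 4-manifolds}, arXiv:1812.11933.

\bibitem[DGNO10]{DGNO} V. Drinfeld, S. Gelaki, D. Nikshych and V. Ostrik, \emph{On braided fusion categories I}, Selecta Math. 16 (2010).

\bibitem[EGNO15]{EGNO} P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik, \emph{Tensor categories}, Math. Surveys Monogr. 205, AMS, 2015.

\bibitem[FH21]{FH} D. S. Freed and M. J. Hopkins, \emph{Reflection positivity and invertible topological phases}, Geom. Topol. 25 (2021).

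\bibitem[FST26]{FST} D. S. Freed, C. I. Scheimbauer and C. Teleman, \emph{Fully local Reshetikhin--Turaev theories}, arXiv:2601.05518.

\bibitem[GJF19]{GJF} D. Gaiotto and T. Johnson-Freyd, \emph{Condensations in higher categories}, arXiv:1905.09566.

\bibitem[GJO19]{GJO} N. Gurski, N. Johnson and A. M. Osorno, \emph{The 2-dimensional stable homotopy hypothesis}, J. Pure Appl. Algebra 223 (2019).

\bibitem[JFR24]{JFR} T. Johnson-Freyd and D. Reutter, \emph{Minimal nondegenerate extensions}, J. Amer. Math. Soc. 37 (2024).

\bibitem[JFY21]{JFY} T. Johnson-Freyd and M. Yu, \emph{Fusion 2-categories with no line operators are grouplike}, Bull. Aust. Math. Soc. 104 (2021).

\bibitem[Juh18]{Juh} A. Juh\'asz, \emph{Defining and classifying TQFTs via surgery}, Quantum Topol. 9 (2018).

\bibitem[KO02]{KO} A. Kirillov and V. Ostrik, \emph{On a $q$-analogue of the McKay correspondence and the ADE classification of $\mathfrak{sl}_2$ conformal field theories}, Adv. Math. 171 (2002).

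\bibitem[LKW17]{LKW} T. Lan, L. Kong and X.-G. Wen, \emph{Modular extensions of unitary braided fusion categories and 2+1D topological/SPT orders with symmetries}, Comm. Math. Phys. 351 (2017).

\bibitem[Lim26]{Lim} G. Lim, \emph{All once-extended 3D TQFTs are Reshetikhin--Turaev theories}, arXiv:2608.26068.

\bibitem[LT26]{LT} R. Luo and J. Tian, \emph{Lifts of symmetries to minimal nondegenerate extensions are unique up to fermion attachment}, arXiv:2610.14847.

\bibitem[MW26]{MW} J. McNamara and Z. Wang, \emph{Wormholes as red herrings: reflection positivity and the reconstruction of unitary quantum field theories}, arXiv:2607.01322.

\bibitem[Reu23]{Reu} D. Reutter, \emph{Semisimple four-dimensional topological field theories cannot detect exotic smooth structure}, J. Topol. 16 (2023).

\bibitem[SP11]{SP} C. J. Schommer-Pries, \emph{The classification of two-dimensional extended topological field theories}, arXiv:1112.1000.

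\bibitem[Ste23]{Ste} G. Stefanich, \emph{Classification of fully dualizable linear categories}, arXiv:2307.16337.

\bibitem[Til98]{Til} U. Tillmann, \emph{$\mathcal S$-structures for $k$-linear categories and the definition of a modular functor}, J. London Math. Soc. 58 (1998).

\end{thebibliography}

\end{document}
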